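\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\del}{\partial}
\newcommand{\hh}{\mathfrak h}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\newtheorem*{example*}{Example}

\begin{document}
\title[Leaves and degeneracy loci]{Leaves and degeneracy loci of holomorphic log-symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bondal--Beauville bound on degeneracy loci for compact K\"ahler Poisson manifolds that are symplectic off a reduced Pfaffian divisor, with arbitrary singularities. The bound holds inside every Poisson subvariety. It comes from a description of the closures of symplectic leaves, which also gives the Poisson Dixmier--Moeglin equivalence for log-symplectic varieties.
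\end{abstract}
\maketitle

Let $X$ be a connected complex manifold of dimension $2n$ with a holomorphic Poisson structure $\Pi$ of generic rank $2n$. The section $\Pi^n$ of $-K_X$ vanishes on the Pfaffian divisor $D$, which contains the degeneracy loci
\[D_{2k}=\{x\in X:\operatorname{rk}\Pi(x)\le 2k\},\qquad 0\le k<n.\]
Ran \cite{ran} studied such \emph{pseudo-symplectic} manifolds when $D$ is mildly singular. In his P-normal case, a local normal form displays all the symplectic leaves and all the $D_{2k}$. This paper is about the leaves and the degeneracy loci when no normal form is available.

\begin{defn}
The pair $(X,\Pi)$ is \emph{log-symplectic} if $D$ is reduced. A \emph{Poisson subvariety} is an irreducible closed subvariety that is a union of symplectic leaves. An \emph{extended leaf} is an orbit of the pseudogroup generated by the flows of all local holomorphic vector fields preserving $\Pi$.
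\end{defn}

\begin{remarks*}
(i) Nothing else is assumed about $D$. In particular $(X,D)$ need not be log canonical, and $\Pi$ need not be holonomic in the sense of \cite{ps}.

(ii) The symplectic leaves inside $D$ are often transcendental, even when $D$ has normal crossings (\S\ref{examples}).
\end{remarks*}

Bondal \cite{bondal} conjectured that any Poisson structure on a Fano manifold satisfies
\begin{equation}\label{bound}
\dim D_{2k}\ge 2k+1\qquad(0\le 2k<\dim X).
\end{equation}
Beauville \cite{bvl} proposed that on a compact Poisson manifold the Fano hypothesis can be replaced by nonemptiness of the locus.\footnote{Beauville writes the statement for the locus of rank exactly $2k$. We use the closed loci, as in Bondal's conjecture. The other reading fails for the linear bracket on $\PP(\mathfrak{sp}_4^*\oplus\C)$, whose rank-$4$ locus is a single leaf.} Polishchuk \cite{pol} and Beauville \cite{bvl} treated the largest degeneracy locus of a Fano manifold. Gualtieri and Pym \cite{gp} proved \eqref{bound} for $k\ge n-2$ on Fano manifolds of dimension $2n$. Druel, Pereira, Pym and Touzet \cite{dppt} recently proved an odd-dimensional counterpart, which completes Bondal's conjecture through dimension $5$. See also Aza \cite{aza}. We settle the log-symplectic case for all $n$ and $k$, without positivity or projectivity, and in a stronger form than was conjectured.

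\begin{thm}\label{main}
Let $(X,\Pi)$ be a compact K\"ahler log-symplectic manifold, let $k\geq0$, and let $W$ be a Poisson subvariety not contained in $D_{2k}$. Then either
\[\dim(W\cap D_{2k})\ge 2k+1,\]
or for some $r>k$ there is a holomorphic $2r$-form $\eta$ on $X$ with $\langle\eta,\Pi^r\rangle=1$. In the second case $D_{2k}$ is empty.
\end{thm}

So a nonempty $D_{2k}$ meets the Zariski closure of \emph{every} leaf of dimension $>2k$ in dimension at least $2k+1$. Taking $W=X$ gives:

\begin{cor}
On a compact K\"ahler log-symplectic manifold, every nonempty $D_{2k}$ with $k<n$ has a component of dimension at least $2k+1$. If $X$ has no nonzero holomorphic forms of positive even degree, for instance if it is rationally connected, then \eqref{bound} holds for all $k$.
\end{cor}

The main obstacle is the transcendence of the leaves. Our second result says that on a log-symplectic manifold this transcendence is of a very restricted kind.

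\begin{thm}\label{structure}
Let $(X,\Pi)$ be log-symplectic.

(i) If $(X,\Pi)$ is compact or algebraic, every extended leaf has the same dimension as its Zariski closure.

(ii) If $(X,\Pi)$ is algebraic and $Y$ is the Zariski closure of a symplectic leaf, then on some smooth variety $Y'$ \'etale over $Y$ the symplectic foliation is defined by closed algebraic $1$-forms.
\end{thm}

When $D$ is locally irreducible, for example normal, the extended leaves are the leaves of the modular foliation of \cite{ps}. These are therefore all algebraic.

Brown and Gordon \cite{bg} asked whether the primitive, the rational and the locally closed Poisson prime ideals of an affine Poisson algebra coincide. Bell, Launois, Le\'on S\'anchez and Moosa \cite{bllm} showed that this \emph{Poisson Dixmier--Moeglin equivalence} fails in general. From Theorem \ref{structure} we deduce:

\begin{thm}\label{dme}
The Poisson Dixmier--Moeglin equivalence holds for the coordinate ring of every smooth affine log-symplectic variety.
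\end{thm}

We do not prove the conjectures of Bondal and Beauville for all Poisson structures, nor even for all pseudo-symplectic ones. The following example shows where the argument needs $D$ to be reduced.

\begin{example*}
For any function $g(y)$, the field $g(y)\del_y+xg'(y)\del_x$ preserves $x^2\del_x\wedge\del_y$. These fields induce all vector fields on the line $x=0$, so they preserve no measure on it. By contrast, the fields preserving $x\del_x\wedge\del_y$ induce only translations of that line.
\end{example*}

The proofs start from a jet argument, valid on any Poisson manifold: formal Poisson vector fields are transitive along the Zariski closure of a leaf. When $D$ is reduced, residues show that these fields form, modulo Hamiltonian ones, an abelian Lie algebra generated by the branches of $D$. A minimal Poisson subvariety therefore carries an invariant transverse volume form. Once we have that, a Hodge-theoretic argument from \cite{dppt} applies.

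\section{Basics and examples}
\subsection{Hamiltonian flows}\label{flows}
In this subsection $(X,\Pi)$ is any Poisson manifold; see \cite{pol,gp}. Write $H_f=\{f,\cdot\}$. A vector field $v$ is \emph{Poisson} if $L_v\Pi=0$, and then
\begin{equation}\label{ideal}
[v,H_f]=H_{v(f)}.
\end{equation}
Let $F_x\subset E_x\subset T_xX$ be the spaces of values at $x$ of germs of Hamiltonian and of Poisson vector fields, respectively. Thus $F_x$ is the tangent space to the symplectic leaf and $E_x$ is the tangent space to the extended leaf.

Any two points of a leaf are related by a composition of local Hamiltonian flows, so the germs of $(X,\Pi)$ at these points are isomorphic. A subset is a union of leaves exactly when these flows preserve it. If a closed analytic set is a union of leaves, so are its irreducible components and its singular locus.

The union of the leaves contained in a closed analytic set $V$ is again closed analytic. Indeed, it is cut out locally by the functions $H_{h_1}\cdots H_{h_m}g$ with $m\ge0$ and $g\in I_V$. Hence the Zariski closure of a leaf is a Poisson subvariety. The same holds in the algebraic category.

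\subsection{Logarithmic Hamiltonians}\label{logham}
Now suppose $(X,\Pi)$ is log-symplectic. Let $f_1,\dots,f_s$ be equations for the local analytic branches of $D$ at a point $x$. A Poisson vector field preserves $D$, hence each branch. In particular $f_i$ divides $\{f_i,g\}$ for all $g$, so
\[Z_i=H_{f_i}/f_i\]
is holomorphic. Off $D$ it equals $H_{\log f_i}$, so it is Poisson. Since $Z_i(f_j)/f_j$ is holomorphic, the bracket
\begin{equation}\label{commute}
[Z_i,Z_j]=H_{Z_i(f_j)/f_j}
\end{equation}
is Hamiltonian. Multiplying $f_i$ by a unit changes $Z_i$ by a Hamiltonian field. So the classes
\[\bar Z_1(x),\dots,\bar Z_s(x)\in E_x/F_x\]
depend, up to order, only on the germ of $(X,\Pi)$ at $x$. The sum $\sum Z_i$ is, up to sign, a modular vector field.

\subsection{Examples}\label{examples}
The P-normal manifolds of \cite{ran} are log-symplectic, and so are the Hilbert schemes of surfaces with a smooth anticanonical curve studied there. The Feigin--Odesskii structures $q_{2n+1,1}$ on $\PP^{2n}$ are log-symplectic as well. Their loci $D_{2k}$ are the secant varieties of an elliptic normal curve and have dimension exactly $2k+1$ (see \cite{fo} and \cite[\S8]{gp}). So Theorem \ref{main} is sharp for all $n$ and $k$.

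The brackets $\{x_i,x_j\}=c_{ij}x_ix_j$ on $\PP^4$, with very general $c_{ij}$, are also log-symplectic. On a coordinate hyperplane the foliation is defined by a form $\sum\lambda_i\,dx_i/x_i$ with irrational ratios $\lambda_i/\lambda_j$, and the two-dimensional leaves are Zariski dense in the hyperplane.

\section{Poisson vector fields}
\subsection{Residues}
For convergent fields, the next lemma amounts to the classical description of closed $1$-forms with simple poles \cite{cm}. Compare also the computations of Poisson cohomology in \cite{ps,mps}. We need the formal version, so we give the proof.

\begin{lem}\label{residue}
Let $(X,\Pi)$ be log-symplectic and $x\in X$. Let $R$ be $\OO_{X,x}$ or its completion. Every Poisson vector field $v$ with coefficients in $R$ has the form
\[v=H_h+\sum a_iZ_i,\qquad h\in R,\quad a_i\in\C.\]
In particular, the $\bar Z_i(x)$ span $E_x/F_x$, and the value at $x$ of any formal Poisson vector field lies in $E_x$.
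\end{lem}

\begin{proof}
The $f_i$ remain prime and pairwise coprime in the completion, by Artin approximation \cite{artin}. The entries of the inverse of a skew-symmetric matrix are, up to sign, sub-Pfaffians divided by the Pfaffian. Hence the closed $2$-form $\Pi^{-1}$ has coefficients in $(f_1\cdots f_s)^{-1}R$. So does the $1$-form $\beta$ defined by $\Pi^\#\beta=v$, and $\beta$ is closed because $v$ is Poisson.

Fix $g=f_i$. By Weierstrass preparation, we can choose coordinates such that $R/(g)$ is finite over the ring $R_0$ of series in $x_1,\dots,x_{2n-1}$ and $\del g/\del x_{2n}\notin(g)$. Then $dg,dx_1,\dots,dx_{2n-1}$ is a basis of the $1$-forms with coefficients in the discrete valuation ring $R_{(g)}$. Let $\del_g,\del_1,\dots,\del_{2n-1}$ be the dual derivations, and write
\[\beta=\frac{a\,dg+\sum b_j\,dx_j}{g},\qquad a,b_j\in R_{(g)}.\]
Closedness gives
\[\del_ja=g\,\del_g(b_j/g)=\del_gb_j-b_j/g.\]
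Therefore $b_j/g\in R_{(g)}$, and then $\del_ja\in gR_{(g)}$.

Let $K$ be the residue field of $R_{(g)}$. It is a finite extension of the fraction field $K_0$ of $R_0$. The $\del_j$ act on $K$, extend the partial derivatives of $K_0$, and kill the class $a_i\in K$ of $a$. They therefore kill the coefficients of the minimal polynomial of $a_i$ over $K_0$. These coefficients are constants, so $a_i\in\C$.

Now $\beta-\sum a_i\,df_i/f_i$ has no pole along any prime divisor, so its coefficients lie in $R$. It is closed, hence equal to $dh$ for some $h\in R$.
\end{proof}

\subsection{Homogeneity}
The next result supplies the Poisson vector fields to which Lemma \ref{residue} will be applied. The idea of using algebraic group orbits on jets comes from Gromov's open-dense orbit theorem \cite{gromov}. Poisson structures are not rigid in his sense, and we obtain only formal fields.

\begin{prop}\label{homog}
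Let $(X,\Pi)$ be any Poisson manifold, analytic or algebraic, and let $Y$ be an irreducible closed subvariety in the same category. Let $\Lambda\subset Y$ be a Zariski dense subset such that the analytic germs of $(X,\Pi)$ at the points of $\Lambda$ are all isomorphic. If $y\in\Lambda$ is a smooth point of $Y$, then every $w\in T_yY$ is the value of a formal Poisson vector field of $X$ at $y$.
\end{prop}

\begin{proof}
Fix $m\ge0$. Let $J$ be the vector space of $m$-jets of bivector fields at $0\in\C^{\dim X}$. The linear algebraic group $G$ of $(m+1)$-jets of coordinate changes fixing $0$ acts algebraically on $J$. On a coordinate chart $U\subset X$, define
\[\tau:U\to J,\qquad \tau(x)=\text{the Taylor polynomial of $\Pi$ of order $m$ at $x$}.\]
The orbit $G\tau(x)$ does not depend on the chart. Put $O=G\tau(y)$. It is a smooth subvariety of $J$, open in its Zariski closure $\bar O$.

The condition $\tau(x)\in\bar O$ defines a closed analytic subset of $X$. In the algebraic case this subset is algebraic, as one sees by using \'etale coordinates. It contains $\Lambda$, hence $Y$. Since $O$ is open in $\bar O$, the map $\tau$ sends a neighborhood of $y$ in $Y$ into $O$. Consequently $d\tau_y(w)$ is tangent to $O$.

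Extend $w$ to a constant vector field in the chart. Then $d\tau_y(w)$ is the $m$-jet of $L_w\Pi$ at $y$. The tangent space to $O$ consists of the $m$-jets of the bivectors $L_u\Pi$ with $u(y)=0$. So for a suitable $u$, the field $v=w-u$ satisfies
\begin{equation}\label{jet}
v(y)=w,\qquad L_v\Pi\equiv0\pmod{\mathfrak m_y^{m+1}}.
\end{equation}

Let $V_m$ be the set of $(m+1)$-jets of vector fields satisfying \eqref{jet}. We have shown that it is a nonempty finite-dimensional affine space. The truncations $V_{m+1}\to V_m$ are affine maps. For fixed $m$, the images of the $V_{m'}$ in $V_m$ form a decreasing sequence of nonempty affine subspaces, so they stabilize. Hence $\varprojlim V_m$ is nonempty, and any of its elements is a field as required.
\end{proof}

Together with Lemma \ref{residue}, this gives:

\begin{cor}\label{tangent}
In the situation of Proposition \ref{homog}, if $(X,\Pi)$ is log-symplectic, then $T_yY\subset E_y=F_y+\sum\C Z_i(y)$.\qed
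\end{cor}

\subsection{Leaves}\label{leaves}
\begin{proof}[Proof of Theorem \ref{structure}]
(i) Let $\Lambda$ be an extended leaf. The germs of $(X,\Pi)$ along $\Lambda$ are isomorphic, and $e=\dim E_x$, for $x\in\Lambda$, is its dimension. The Zariski closure of $\Lambda$ has finitely many irreducible components $Y$, and $\Lambda\cap Y$ is Zariski dense in each. Corollary \ref{tangent} gives $\dim Y\le e$. The closure has dimension at least $e$ because it contains $\Lambda$.

(ii) Let the leaf have dimension $2r$, and put $q=\dim Y-2r$. Choose a point $y$ of the leaf that is smooth on $Y$. By Corollary \ref{tangent}, there are constant linear combinations $v_1,\dots,v_q$ of the $Z_i$ whose values at $y$ lie in $T_yY$ and give a basis of $T_yY/F_y$.

The analytic branches of $D$ at $y$ are defined over the henselization of the algebraic local ring \cite{artin}. So we may take the $f_i$ and $v_j$ to be algebraic on an affine \'etale neighborhood of $y$ in $X$. Let $Y'$ be the preimage of $Y$ there, shrunk so as to be smooth and irreducible. The germ of the leaf at $y$ is Zariski dense in $Y$, hence in $Y'$.

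We claim that $v_j$ is tangent to $Y'$. Let $I$ be the ideal of $Y'$, which is stable under Hamiltonian fields. For $g\in I$, repeated use of \eqref{ideal} gives
\[H_{h_1}\cdots H_{h_m}(v_jg)\equiv v_j(H_{h_1}\cdots H_{h_m}g)\pmod I.\]
The right side vanishes at $y$ because $v_j(y)\in T_yY$. So $v_jg$ vanishes on the germ of the leaf, hence on $Y'$. This proves the claim.

The rank of $\Pi$ is at most $2r$ on $Y$. After shrinking $Y'$ around $y$, therefore, $F$ is a subbundle of $T_{Y'}$ and the $v_j$ form a frame of $T_{Y'}/F$. Let $\alpha_1,\dots,\alpha_q$ be the dual $1$-forms. Their common kernel is $F$. The Hamiltonian fields and the $v_j$ span $T_{Y'}$, and each $\alpha_i$ is constant on each of these fields. The bracket of any two of them is Hamiltonian, by \eqref{ideal} and \eqref{commute}. Cartan's formula now gives $d\alpha_i=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}
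We assume that $W\cap D_{2k}$ is empty or has dimension at most $2k$, and we construct $\eta$.

\subsection{Step 1: a minimal Poisson subvariety}
Among the Poisson subvarieties of $W$ not contained in $D_{2k}$, choose one of least dimension and call it $Y$. Put
\[S=Y\cap D_{2k},\qquad Y^\circ=Y\setminus S.\]
Then $\dim S\le2k$, and we claim:
\begin{quote}
$(*)$ A nonempty closed analytic subset of $Y^\circ$ that is a union of leaves equals $Y^\circ$.
\end{quote}
Indeed, an irreducible component $V$ of such a set is a union of leaves, so $\dim V\ge2k+2>\dim S$. By the Remmert--Stein theorem, the closure of $V$ in $X$ is analytic. It is irreducible, invariant under Hamiltonian flows and not contained in $D_{2k}$. By minimality it equals $Y$.

Applying $(*)$ to the singular locus and to the rank loci, we see that $Y^\circ$ is smooth and that $\Pi$ has constant rank $2r>2k$ on it. Thus $F$ is a regular foliation of $Y^\circ$. Denote its codimension by $q$ and its normal bundle by $N=T_{Y^\circ}/F$. By $(*)$ and \S\ref{flows}, every leaf in $Y^\circ$ is Zariski dense in $Y^\circ$. So Corollary \ref{tangent}, applied in $X\setminus S$, gives
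\begin{equation}\label{inclusion}
N_y\subset E_y/F_y\qquad\text{for every }y\in Y^\circ.
\end{equation}

\subsection{Step 2: from branches to a transverse volume}
Define a Hermitian norm on the dual of $E_y/F_y$ by
\begin{equation}\label{metric}
|\lambda|^2=\sum_{i=1}^s|\lambda(\bar Z_i(y))|^2.
\end{equation}
It is positive definite by Lemma \ref{residue}. By \S\ref{logham}, it depends only on the germ of $(X,\Pi)$ at $y$. Through \eqref{inclusion} it gives a Hermitian metric on each $N_y$, and these metrics are preserved by Hamiltonian flows.

We check that the metric on $N$ is smooth. If $Y\not\subset D$, then $Y$ contains the open leaf and $N=0$. So assume $Y\subset D$. Let $\tilde D\to D$ be the normalization and let $\tilde Y$ be the reduced preimage of $Y^\circ$. The map $\tilde Y\to Y^\circ$ is finite and surjective. The points of $Y^\circ$ over which it fails to be an unramified covering form a proper closed analytic subset. Since normalization is functorial, Hamiltonian flows preserve this subset. By $(*)$ it is empty.

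The points of $\tilde D$ over a point of $D$ correspond to the branches there. Let $f_1,\dots,f_s$ define the branches at $y\in Y^\circ$. The normalization of $\{f_i=0\}$ has exactly one point over $y$, hence exactly one over each nearby $y'\in Y^\circ$. So the same functions $f_1,\dots,f_s$ define the branches at $y'$, and the same holomorphic fields $Z_i$ give the classes $\bar Z_i(y')$.

It follows that the locus in $Y^\circ$ where $\dim E_y$ is less than its maximum is closed analytic. This locus is a union of leaves, so it too is empty. Hence $E/F$ is a holomorphic vector bundle on $Y^\circ$, formula \eqref{metric} defines a smooth metric on it, and $N$ is a subbundle.

Let $\mu$ be the volume form of the metric on $N$, viewed as a smooth positive $(q,q)$-form on $Y^\circ$. If $q=0$ we take $\mu=1$. Contraction with $F\oplus\bar F$ kills $\mu$, and Hamiltonian flows preserve $\mu$. By Cartan's formula, contraction with $F\oplus\bar F$ kills $d\mu$ as well. Since $d\mu$ has degree $2q+1$, we conclude that
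\[d\mu=0.\]

\subsection{Step 3: from the transverse volume to a holomorphic form}
This step follows Druel, Pereira, Pym and Touzet \cite[\S3 and Prop.~4.1]{dppt}, who deduce $h^{0,2r}(X)>0$ from the existence of an invariant current. We repeat their argument because we need to keep track of the pairing with $\Pi^r$.

Put $p=2r$, so that $\dim S\le p-2$. We use two extension theorems.

(a) A closed positive current of bidimension $(p,p)$, defined off an analytic set of dimension less than $p$, extends across that set as a closed positive current (Harvey \cite[Thm.~6]{harvey}).

(b) If $\mathcal V$ is a vector bundle on $X$ and $i\le\operatorname{codim}S-2$, then the restriction $H^i(X,\mathcal V)\to H^i(X\setminus S,\mathcal V)$ is bijective (Scheja \cite{scheja}). In our situation this applies to $i=2n-p$.

By Step 2, the formula
\[\langle T,\gamma\rangle=\int_{Y^\circ}\mu\wedge\gamma\]
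defines a nonzero closed positive current of bidimension $(p,p)$ on $X\setminus S$. Extend it to $X$ by (a). It has a class $[T]\in H^{2n-p}(X,\Omega^{2n-p}_X)$, and $\langle T,\kappa^p\rangle>0$ for a K\"ahler form $\kappa$.

Along $Y^\circ$ the polyvector $\Pi^r$ generates $\det F$. Locally on $Y^\circ$, choose a holomorphic $p$-form $\Phi$ with $\langle\Phi,\Pi^r\rangle=1$. Two choices differ by an element of the ideal generated by $N^*$, so $\mu\wedge\Phi$ is globally defined. It is $\bar\del$-closed. Hence
\[\langle\Theta,\beta\rangle=\int_{Y^\circ}\mu\wedge\Phi\wedge\beta\]
defines a $\bar\del$-closed current of bidimension $(0,p)$ on $X\setminus S$. By (b), its class extends to a class $\theta\in H^{2n-p}(X,K_X)$.

Let $\iota:\Omega^p_X\to\OO_X$ be contraction with $\Pi^r$, and let $\iota^t:K_X\to\Omega^{2n-p}_X$ be its transpose. For any $(p,p)$-form $\gamma$ on $X$ we have
\[\mu\wedge\gamma=\mu\wedge\Phi\wedge\iota\gamma\qquad\text{on }Y^\circ.\]
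Thus $T=\iota^t\Theta$ on $X\setminus S$. The injectivity in (b) gives $[T]=\iota^t\theta$ on $X$.

By the hard Lefschetz theorem, $\theta=[\eta\wedge\kappa^{2n-p}]$ for some holomorphic $p$-form $\eta$. Therefore
\[0<\langle T,\kappa^p\rangle=\int_X\eta\wedge\kappa^{2n-p}\wedge\iota(\kappa^p)=c\int_X\langle\eta,\Pi^r\rangle\,\kappa^{2n},\]
where $c$ depends only on $n$ and $p$. The last equality holds pointwise: the integrand is a unitarily invariant bilinear expression in $\eta$ and $\Pi^r$, so it is a multiple of the natural pairing.

The holomorphic function $\langle\eta,\Pi^r\rangle$ on $X$ is thus a nonzero constant, and we rescale $\eta$ to make it $1$. In particular $\Pi^r$ vanishes nowhere, so $D_{2k}$ is empty. This proves Theorem \ref{main}.\qed

\begin{remarks*}
(i) Reducedness of $D$ was used only at points of $Y^\circ$. So the theorem holds on any compact K\"ahler pseudo-symplectic manifold, provided $W$ meets the multiple components of $D$ only inside $D_{2k}$.

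(ii) The K\"ahler hypothesis enters only in Step 3.
\end{remarks*}

\section{The Dixmier--Moeglin equivalence}
Let $Y$ be a Poisson subvariety of a smooth affine Poisson variety. Its ideal is \emph{primitive} if some leaf is Zariski dense in $Y$. It is \emph{rational} if all rational Casimir functions on $Y$ are constant. It is \emph{locally closed} if the union of the proper Poisson subvarieties of $Y$ is not Zariski dense. In general, locally closed implies primitive, and primitive is equivalent to rational \cite{bg,bllm}. So Theorem \ref{dme} follows from the next statement.

\begin{prop}
Let $Y$ be the Zariski closure of a symplectic leaf in a smooth algebraic log-symplectic variety. Then $Y$ has a nonempty Zariski open subset such that every leaf meeting it is Zariski dense in $Y$.
\end{prop}

\begin{proof}
Take $Y'$, $y$ and $\alpha_1,\dots,\alpha_q$ as in \S\ref{leaves}. We may assume that $Y'$ is affine and that $F$ has a frame $\xi_1,\dots,\xi_{2r}$ on it. It suffices to show that the germ of the leaf through $x$ is Zariski dense in $Y'$ for all $x$ in a Zariski neighborhood of $y$.

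There is a morphism $\phi$ from $Y'$ to a connected commutative algebraic group $A$ such that $\alpha_j=\phi^*\theta_j$ for invariant forms $\theta_j$ (see \cite{fw}). To recall the construction, start with the quasi-Albanese variety of $Y'$ and pull back to it the universal vector extension of its abelian quotient. The Albanese map lifts to the resulting group because $Y'$ is affine, and invariant forms then represent all of $H^1(Y',\C)$. The remaining exact forms are pulled back from a vector group. We may assume that $\phi(y)=0$ and that $\phi(Y')$ generates $A$.

Regard $d\phi$ as a $1$-form with values in $\operatorname{Lie}A$. Let $\hh_x\subset\operatorname{Lie}A$ be the span of $d\phi(F)$ along the germ of the leaf through $x$. Equivalently, $\hh_x$ is spanned by the values at $x$ of the regular functions
\[\xi_{i_1}\cdots\xi_{i_m}\big(d\phi(\xi_j)\big),\qquad m\ge0.\]
A linear form that kills $\hh_y$ kills $d\phi(F)$ on a dense leaf germ, hence on all of $Y'$. So $\hh_x\subset\hh_y$ for all $x$. By semicontinuity, equality holds on a Zariski neighborhood of $y$.

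Fix $x$ in this neighborhood and let $V\subset Y'$ be the Zariski closure of its leaf germ. Let $B$ be the connected algebraic subgroup generated by $\phi(V)-\phi(x)$. Its Lie algebra contains $\hh_x=\hh_y$. So the map $Y'\to A/B$ is constant on the leaf germ through $y$, hence constant. Therefore $B=A$.

Suppose $V\ne Y'$. The fields $\xi_i$ are tangent to $V$, and the annihilator of $F$ in $\Omega^1_V$ has generic rank less than $q$. So there is a nontrivial relation
\[\sum g_j\,\alpha_j|_V=0,\qquad g_j\in\C(V).\]
As in Ax \cite{ax}, choose one with the fewest nonzero terms and with some $g_j=1$. Since $L_{\xi_i}\alpha_j=0$, differentiation gives the shorter relation $\sum\xi_i(g_j)\alpha_j|_V=0$. Hence $\xi_i(g_j)=0$ for all $i,j$. The $g_j$ are then constant on a dense leaf germ of $V$, so they are constants.

The invariant form $\theta=\sum g_j\theta_j$ thus pulls back to zero on the smooth locus of $V$. It therefore pulls back to zero, generically, under
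\[V^{2m}\to A,\qquad(x_1,\dots,x_{2m})\mapsto\sum(-1)^i\phi(x_i).\]
This map is dominant for large $m$ because $B=A$. So $\theta=0$, which contradicts the independence of the $\alpha_j$ on $Y'$. Hence $V=Y'$.
\end{proof}

\end{document}
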